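\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\header}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathrm{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\clip}{\mathrm{clip}}

\title{PCWalk: Width-Independent Mixed Packing and Covering\\ in $\tO\big(N+\sqrt{N(m+n)}/\e\big)$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{mixed packing and covering} linear program asks for a vector $x\ge 0$ with $Px\le\one$ and $Cx\ge\one$, where $P$ and $C$ are nonnegative matrices. Suppose there are $m$ constraints, $n$ variables and $N$ nonzero entries, and that relative error $\e$ is allowed. Pure packing and pure covering programs can be solved in $\tO(N/\e)$ time, and also in $\tO(N+(m+n)/\e^2)$ time. To our knowledge, neither bound was known for mixed programs.

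This paper gives PCWalk, a Las Vegas algorithm that solves every mixed program in $\tO\big(N+\sqrt{N(m+n)}/\e\big)$ expected time. This implies both bounds, and it improves on them even for pure programs. PCWalk estimates matrix-vector products with the variance bounded backward walks that Wei et al.\ designed for SimRank. Such walks need a substochastic matrix, and we show how to learn a suitable rescaling of the constraints while the program is being solved. With exact products in place of the walks, the algorithm is deterministic and has $\tO(N/\e)$ work and $\tO(1/\e)$ parallel depth.
\end{abstract}

\section{Introduction}\label{sec:intro}

Linear programs with nonnegative data are among the most common in algorithm design. They describe fractional matchings and set covers, load balancing, and the nonnegative linear systems of tomography~\cite{PST95,Young01}. Their general form is
\begin{equation}\label{eq:lp}
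\text{find } x\ge 0 \text{ such that } Px\le\one \text{ and } Cx\ge\one ,
\end{equation}
where $P$ and $C$ are nonnegative. The rows of $P$ are the \emph{packing rows} and those of $C$ are the \emph{covering rows}. The program is \emph{pure} if one of the two matrices has a single row, which then serves as the objective. We write $m$ for the total number of rows, $n$ for the number of columns, $N$ for the number of nonzero entries, and $K=m+n$. We assume that no constraint is empty and no variable is unused, so $K\le 2N$. We study the following problem.

\begin{definition}[Approximate Mixed Packing and Covering]\label{def:problem}
Given $P$, $C$ and $\e\in(0,1/2]$, return either a \emph{solution} $x\ge0$ with $Px\le(1+\e)\one$ and $Cx\ge\one$, or a \emph{certificate} $p,c\ge0$ with $C^\top c\le P^\top p$ and $\one^\top c>\one^\top p$.
\end{definition}

A certificate proves that \eqref{eq:lp} is infeasible, because a feasible $x$ would give $\one^\top c\le c^\top Cx\le p^\top Px\le\one^\top p$. We charge unit cost for an arithmetic operation or a uniform random number, and $\tO$ hides powers of $\log(K/\e)$.

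\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.3}
\caption{Comparison with the best first-order solvers known to us. Here $w$ is the width.}\label{tbl:compare}
\begin{tabular}{|l|c|c|c|}\hline
Algorithm & Programs & Time or work & Parallel depth\\\hline
PCWalk (Theorem~\ref{thm:time}) & mixed & $\tO(N+\sqrt{NK}/\e)$ & --\\
PCWalk, exact products (Theorem~\ref{thm:parallel}) & mixed & $\tO(N/\e)$ & $\tO(1/\e)$\\\hline
Young~\cite{Young14} & mixed & $\tO(N/\e^2)$ & --\\
Chekuri and Quanrud~\cite{CQ18} & mixed & $\tO(N/\e+m/\e^2+n/\e^3)$ & --\\
Mahoney et al.~\cite{MRWZ16} & mixed & $\tO(N/\e^3)$ & $\tO(1/\e^3)$\\
Boob et al.~\cite{BSW19} & mixed & $\tO(wN/\e)$ & $\tO(w/\e)$\\\hline
Koufogiannakis and Young~\cite{KY14} & pure & $\tO(N+K/\e^2)$ & --\\
Accelerated coordinate descent~\cite{AO19,WRM16} & pure & $\tO(N/\e)$ & --\\
Mahoney et al.~\cite{MRWZ16} & pure & $\tO(N/\e^2)$ & $\tO(1/\e^2)$\\\hline
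\end{tabular}
\end{table}

\header{Width.} Many iterative methods search a fixed region, such as the box $0\le x_j\le 1/\max_iP_{ij}$. Their running time grows with the \emph{width}, the largest value that a row can take in that region. The width can be polynomial in $n$ even on simple instances. Since the work of Luby and Nisan~\cite{LN93}, the goal has been to obtain bounds that do not depend on it.

\header{Motivations.} Two techniques improve on $\tO(N/\e^2)$ for pure programs. The first is sampling. Koufogiannakis and Young~\cite{KY14} obtained $\tO(N+K/\e^2)$ time, in which $\e$ no longer multiplies the input size. They asked whether their method extends to mixed programs, to nonnegative systems $Ax\approx b$, and to covering with upper bounds on the variables. The closest answer is the $\tO(N/\e+m/\e^2+n/\e^3)$ bound of Chekuri and Quanrud~\cite{CQ18}. The second technique is acceleration, which gives $\tO(N/\e)$ time~\cite{AO19,WRM16}. For mixed programs, a $1/\e$ dependence has come at the price of a factor of the width~\cite{BSW19}. So there are three questions: whether sampling extends to mixed programs, whether acceleration does, and whether the two can be combined.

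\header{Our contributions.} We answer all three questions positively, up to logarithmic factors.

(1) We give PCWalk, which solves the problem of Definition~\ref{def:problem} in expected time
\begin{equation}\label{eq:time}
O\Big(N\log^2\frac K\e+\frac{\sqrt{NK}}{\e}\log^6\frac K\e\Big).
\end{equation}
Since $\sqrt{NK}/\e$ is at most $\sqrt2N/\e$ and at most $N+K/\e^2$, both of the bounds for pure programs extend to mixed programs. When $N=K/\e$, each of those bounds is $\tO(K/\e^2)$, while \eqref{eq:time} is $\tO(K/\e^{3/2})$. Table~\ref{tbl:compare} gives the comparison.

(2) Our sampler is adapted from the \emph{Variance Bounded Backward Walk} in the PRSim algorithm of Wei et al.~\cite{PRSim}. It propagates a vector through a graph while reading only a prefix of each adjacency list. Its variance is small because the weights entering each node sum to at most one. A constraint matrix has no such property, but our rescaling provides it. Every primal and dual variable receives a \emph{cap} on its value and a \emph{scale}, which plays the role of the in-degree. Caps start tiny and grow on demand. An energy argument shows that the resulting box has polylogarithmic width on the packing rows, and that each cap and scale changes only polylogarithmically often.

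(3) The same rescaling, with exact products, gives a deterministic algorithm with $\tO(N/\e)$ work and $\tO(1/\e)$ depth. The best width-independent depths that we know of at nearly linear work are $\tO(1/\e^3)$ for mixed programs and $\tO(1/\e^2)$ for pure programs~\cite{MRWZ16}.

\section{Preliminaries}\label{sec:prelim}

Table~\ref{tbl:notation} lists the main symbols. We write $\circ$ for the entrywise product, $y_+=\max\{y,0\}$, and $\clip(y)=\min\{y_+,1\}$. The last two act entrywise on vectors.

\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.2}
\caption{Notation.}\label{tbl:notation}
\begin{tabular}{|l|l|}\hline
\textbf{Symbol} & \textbf{Meaning}\\\hline
$i$;\ \ $j$;\ \ $k,l$ & a row; a column; nodes of either kind\\
$S$, $G$ & the signed and unsigned matrices of the constraint graph\\
$F_k(u)$ & the violation at node $k$ of the primal-dual vector $u=(x,p,c)$\\
$v_k$, $q_k$, $\mu_k$ & the cap, scale and mass $\mu_k=v_kq_k$ of node $k$\\
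$\sigma_{kl}$ & the transition weight $G_{kl}v_l/q_k$\\
$z$, $h$, $a$ & the current point, its trailing copy, and the snapshot\\
$R_k$ & the charge of node $k$\\
$\omega_i$ & the price of packing row $i$\\\hline
\end{tabular}
\end{table}

\header{Normalization.} We simplify the input in $O(N)$ time. If column $j$ of $P$ is zero, we make $x_j$ large enough to satisfy every covering row in which it appears, and we delete the column and those rows. We rescale the other variables so that $\max_iP_{ij}=1$. Finally, we delete each covering row whose entries sum to more than $n/\e$. Our solution will have $x_j\ge\e/n$ for all remaining $j$, so it will satisfy these rows. A certificate for the reduced program extends by zeros to the original one. Thus we may assume that
\begin{equation}\label{eq:normal}
\max_iP_{ij}=1 \text{ for each } j, \text{ and each row of $P$ or $C$ has sum at most } n/\e .
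\end{equation}
We keep the original values of $m,n,N,K$, which from now on serve only as upper bounds.

\header{The constraint graph.} The \emph{nodes} are the rows and the columns, and each nonzero entry is an edge. Define a skew-symmetric matrix $S$ on the nodes by $S_{ij}=-S_{ji}=P_{ij}$ for a packing row $i$, and $S_{ij}=-S_{ji}=-C_{ij}$ for a covering row $i$. All other entries are zero. Let $G_{kl}=|S_{kl}|$. Let $b_k$ be $1$ on packing rows, $-1$ on covering rows and $0$ on columns.

A vector $u=(x,p,c)$ has parts indexed by the columns, the packing rows and the covering rows. Its \emph{violation} is
\[
F(u)=Su-b=\big(C^\top c-P^\top p,\ \ Px-\one,\ \ \one-Cx\big).
\]
Since $S$ is skew-symmetric,
\begin{equation}\label{eq:skew}
u^\top F(u)=\one^\top c-\one^\top p .
\end{equation}

\header{Backward walks.} PRSim~\cite{PRSim} has to send a value from a node $l$ to each out-neighbor $k$ with weight proportional to $1/d_{in}(k)$. It keeps the out-neighbors sorted by in-degree and draws one random threshold for $l$. The neighbors that pass the threshold form a prefix of the list, and each small update is either dropped or rounded up without bias. The cost is then proportional to the total weight sent, rather than to the number of edges. Moreover, the second moments are bounded through the same linear recurrence as the means. PRSim pairs this sampler with an index, which stores the part of the answer that would be expensive to sample. We use the sampler, and our stored snapshot product resembles this index.

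\section{PCWalk Algorithm}\label{sec:alg}

We first describe the rescaling and the walk that it permits. We then show how to move a point inside the box defined by the caps, and how to grow the box. The lemmas are proved in Appendix~\ref{app:proofs}.

\subsection{Caps, Scales and Transition Weights}

Each node $k$ has a \emph{cap} $v_k>0$ and a \emph{scale} $q_k>0$. Its \emph{mass} is $\mu_k=v_kq_k$ and its \emph{load} is $(Gv)_k$. In the expressions $Pv$ and $Cv$, only the caps of the columns are used. Thus the load of row $i$ is $(Pv)_i$ or $(Cv)_i$.

\begin{definition}[Balanced caps and scales]
The pair $(v,q)$ is \emph{balanced} if $(Gv)_k\le q_k$ for every node $k$, and $q_i\ge1$ for every row $i$.
\end{definition}

Define the \emph{transition weights} $\sigma_{kl}=G_{kl}v_l/q_k$. Since $G$ is symmetric, a balanced pair satisfies
\begin{equation}\label{eq:substochastic}
\sum_l\sigma_{kl}\le1
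\qquad\text{and}\qquad
\sum_k\mu_k\sigma_{kl}=v_l(Gv)_l\le\mu_l .
\end{equation}
We represent a vector $0\le u\le v$ as $u=v\circ z$, where $z$ has entries in $[0,1]$. Put
\[
f_k(z)=F_k(v\circ z)/q_k,\qquad \|z\|_\mu^2=\sum_k\mu_kz_k^2 .
\]
For a balanced pair, $|f_k(z)|\le2$ whenever $z$ has entries in $[0,1]$.

The algorithm uses the following parameters:
\begin{gather*}
B=\max\{2,\lceil N/K\rceil\},\qquad \rho=1/B,\qquad \theta=\sqrt\rho/5,\\
M=300L^2,\qquad \Lambda=3LM,\qquad W=L\Lambda,\qquad \tau=\frac{\e}{8W},\qquad T=\Big\lceil\frac{3L^2}{\theta\tau}\Big\rceil .
\end{gather*}
Here $L$ is the least positive integer with $L\ge5\log_2(KT)$. We have $T=O(L^6\sqrt B/\e)$ and $B\le K$, so $L=O(\log(K/\e))$. Also $\theta<1/7$ and $T>2^{18}$, so $L\ge90$. The step size is $\theta$, the number of steps is $T$, and $W$ will bound the width of the box on the packing rows.

\subsection{Estimating Products with Backward Walks}

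Given a vector $d$, we want to estimate $(S(v\circ d))_k/q_k$ for all $k$ in $O(K)$ time. We store the neighbors $k$ of each node $l$ in decreasing order of $G_{kl}/q_k$. This is also the decreasing order of $\sigma_{kl}$, and it does not depend on the caps.

Algorithm~\ref{alg:walk} performs one level of a backward walk on these lists. No transition weight exceeds one, so we do not need the branch of~\cite{PRSim} that handles large updates exactly. We do need one extra output: each node $k$ records the sum $Q_k$ of the squares of the increments it receives.

\begin{algorithm}[h]
\caption{Walk$(d)$}\label{alg:walk}
$\xi\gets0$, $Q\gets0$\;
\For{each node $l$}{
 draw $r$ uniformly from $(0,1)$\;
 \For{each neighbor $k$ of $l$, in order, until the first one with $\sigma_{kl}<r$}{
  $\xi_k\gets\xi_k+\mathrm{sign}(S_{kl})\,d_l$, \quad $Q_k\gets Q_k+d_l^2$\;
 }
}
\Return $(\xi,Q)$\;
\end{algorithm}

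\header{Analysis.} The walk is unbiased, and its cost does not depend on $N$.

\begin{lemma}\label{lem:mean}
If $(v,q)$ is balanced, then $\E[\xi_k]=(S(v\circ d))_k/q_k$ for every $k$, and Algorithm~\ref{alg:walk} takes $O(K)$ expected time.
\end{lemma}

The next lemma bounds the total variance. It also shows that $Q_k$ controls the error at the single node $k$, however small its mass is.

\begin{lemma}\label{lem:variance}
If $(v,q)$ is balanced and $|d_l|\le1/2$ for all $l$, then
\[
\E\|\xi\|_\mu^2\le2\|d\|_\mu^2,\qquad
\E\sum_k\mu_kQ_k\le\|d\|_\mu^2,\qquad
\E\exp\big(\E[\xi_k]-\xi_k-Q_k\big)\le1 \ \text{ for every } k.
\]
\end{lemma}

\subsection{Moving inside the Box}

We maintain three vectors with entries in $[0,1]$: the current point $z$, a copy $h$ that trails it, and a \emph{snapshot} $a$. The \emph{index} stores the product $S(v\circ a)$ exactly, so $f(a)$ is available in $O(K)$ time. Every $B$ steps we set $a\gets h$ and rebuild the index. In between, the walk estimates only the difference from the snapshot.

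\begin{algorithm}[h]
\caption{Step}\label{alg:step}
$(\bar z,\,h)\gets\big((1-\rho)z+\rho h,\ (1-\rho)h+\rho z\big)$\;
$\hat z\gets\clip(\bar z+\theta f(a))$\;
$(\xi,Q)\gets\mathrm{Walk}(\theta(\hat z-a))$\;
$y\gets\bar z+\theta f(a)+\xi$, \quad $z\gets\clip(y)$\;
$R\gets R+(y-\one)_++Q$\;
\Return $u=v\circ\hat z$\;
\end{algorithm}

Algorithm~\ref{alg:step} is a variance-reduced extragradient step in the style of~\cite{AM22}. Line~1 draws $z$ and $h$ together, which dissipates enough energy to pay for the variance of the walk. Lines~2--4 move each coordinate in the direction of its violation. Let $\E_t$ denote expectation conditioned on everything before the walk of step $t$. By Lemma~\ref{lem:mean},
\begin{equation}\label{eq:unbiased}
\theta f(a)+\E_t[\xi]=\theta f(\hat z).
\end{equation}

Line~5 updates the \emph{charge} $R_k$. A node can stay violated for a long time for two reasons: its cap holds it back, or sampling noise hides the violation. The term $(y_k-1)_+$ measures the first and $Q_k$ measures the second. In both cases we respond by enlarging the cap.

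\subsection{Growing the Box}

Raising the cap of a column increases the width. To limit this, we give each packing row an exponential \emph{price}, and we tie the scale of each column to the prices of its rows:
\begin{equation}\label{eq:price}
\omega_i=\frac1m\,2^{\lfloor(Pv)_i/\Lambda\rfloor},
\qquad
q_j=2^{\lceil\log_2(P^\top\omega)_j\rceil}.
\end{equation}
An expensive column has a large scale, so it moves slowly and gains charge slowly. The initial values are
\begin{equation}\label{eq:init}
v_j=\e/n \ \text{ for columns},\qquad v_i=\e/(nm^2) \text{ and } q_i=1 \ \text{ for rows}.
\end{equation}

Algorithm~\ref{alg:repair} runs after each step. It enlarges the caps of the nodes whose charge has reached $L$, and then restores balance. A row is rebalanced by doubling its scale and halving its cap, which preserves its mass. A column is rebalanced by raising its cap until either the caps of its rows have fallen enough or its own scale has risen enough. We call the raise in Line~3 \emph{charged} and those in Line~4 \emph{forced}.

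\begin{algorithm}[h]
\caption{Repair}\label{alg:repair}
\SetKwProg{Proc}{Procedure}{}{}
double $v_i$ for each row $i$ with $R_i\ge L$\;
\lIf{the total mass of the rows exceeds $M$}{\textbf{abort}}
Raise$(\{\text{columns } j: R_j\ge L\})$\;
\lWhile{$X=\{\text{columns } j:(Gv)_j>q_j\}$ is nonempty}{Raise$(X)$}
\BlankLine
\Proc{\textnormal{Raise}$(X)$}{
 $v_j\gets(1+1/L)\,v_j$ for each $j\in X$\;
 double $q_i$ and halve $v_i$ for each row $i$ with $(Gv)_i>q_i$\;
 update the prices and the column scales by \eqref{eq:price}\;
 \lIf{$\one^\top\omega>4$}{\textbf{abort}}
}
\end{algorithm}

Whenever the cap or the scale of node $k$ changes, we \emph{reset} $k$: we remove its contribution from the index and set $z_k=h_k=a_k=R_k=0$. An \emph{epoch} of $k$ is a maximal sequence of consecutive steps with no reset of $k$ between them. The values $v_k,q_k,\mu_k$ are constant during an epoch.

\begin{lemma}\label{lem:repair}
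As long as the algorithm has not aborted, the following hold.
\begin{enumerate}
\item[(a)] Column caps, row masses, prices and all scales never decrease.
\item[(b)] $Pv\le W\one$, and $q_i\le1+2(Gv)_i$ for every row $i$.
\item[(c)] Each row is reset fewer than $L$ times and each column fewer than $L^2$ times. Each scale and each price takes at most $L$ values.
\item[(d)] At the start of each step, $(v,q)$ is balanced and all charges are below $L$.
\end{enumerate}
All calls to Algorithm~\ref{alg:repair} together take $O(NL^2+TK)$ time, including the upkeep of the sorted lists and the resets.
\end{lemma}

\subsection{Putting Things Together}

Algorithm~\ref{alg:main} gives one run of PCWalk. It keeps the running sum $D$ of the quantity in \eqref{eq:skew}. If $D$ becomes large, it builds a certificate from the dual iterates and the prices (Line~5). Otherwise it averages the primal iterates and adds a small multiple of the column caps (Line~8). This addition compensates for the errors on covering rows with large scales.

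\begin{algorithm}[h]
\caption{PCWalk (one run)}\label{alg:main}
\KwIn{Matrices $P,C$ satisfying \eqref{eq:normal}; error parameter $\e$}
\KwOut{A solution, a certificate, or an abort}
set $v,q,\omega$ by \eqref{eq:price} and \eqref{eq:init}, sort the lists, and set $z,h,a,R,D$ and the index to $0$\;
\For{$t=1$ \KwTo $T$}{
 $u_t=(x_t,p_t,c_t)\gets$ Step\;
 $D\gets D+\theta(\one^\top c_t-\one^\top p_t)$\;
 \lIf{$D>24L^3$}{\Return $p=6L^3\omega+\theta\sum_{s\le t}p_s$ and $c=\theta\sum_{s\le t}c_s$}
 Repair\;
 \lIf{$B$ divides $t$}{set $a\gets h$ and rebuild the index}
}
\Return $x$, where $x_j=(\bar x_j+2\tau v_j)/(1-\tau)+\e/n$ and $\bar x=\frac1T\sum_tx_t$\;
\end{algorithm}

\header{Error Analysis.} We first show that aborts are unlikely. Let $\Gamma$ be the total mass-weighted charge of the run:
\[
\Gamma=\sum_t\sum_k\mu_k\big((y_k-1)_++Q_k\big).
\]
The outer sum is over the executed steps, and $\mu,y,Q$ take their values in step $t$. The only net source of energy is the quantity in \eqref{eq:skew}, and charge uses energy up. This gives the following bound, in which $D$ has its final value.

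\begin{lemma}\label{lem:energy}
$\E[\Gamma]\le\E[D]\le25L^3$.
\end{lemma}

Charge in turn pays for all growth of the box, including the forced raises.

\begin{lemma}\label{lem:abort}
A run with $\Gamma\le250L^3$ does not abort.
\end{lemma}

Finally, no node accumulates much violation within one epoch.

\begin{lemma}\label{lem:epoch}
With probability at least $9/10$, every epoch $I$ of every node $k$ satisfies $\theta\sum_{t\in I}F_k(u_t)\le3Lq_k$, where $q_k$ is the scale during $I$.
\end{lemma}

By Markov's inequality and these three lemmas, with probability at least $4/5$ the run does not abort and the event of Lemma~\ref{lem:epoch} holds. Consider such a run. Sum over the epochs, using parts (a) and (c) of Lemma~\ref{lem:repair}. With the final scales, every row $i$ and every column $j$ satisfy
\begin{equation}\label{eq:total}
\theta\sum_tF_i(u_t)\le3L^2q_i,
\qquad
\theta\sum_tF_j(u_t)\le3L^3q_j\le6L^3(P^\top\omega)_j .
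\end{equation}

Suppose the run ends in Line~5. The bound for columns in \eqref{eq:total} says that $C^\top c\le P^\top p$. Since $\one^\top\omega\le4$, we also have $\one^\top c-\one^\top p=D-6L^3\,\one^\top\omega>0$. So $(p,c)$ is a certificate.

Suppose it ends in Line~8. Divide the bound for rows in \eqref{eq:total} by $\theta T\ge3L^2/\tau$ and apply Lemma~\ref{lem:repair}(b). This gives
\[
P\bar x\le(1+\tau)\one+2\tau Pv,
\qquad
C\bar x\ge(1-\tau)\one-2\tau Cv .
\]
The second inequality implies $Cx\ge\one$. The first, together with $Pv\le W\one$ and $P_{ij}\le1$, implies
\[
(Px)_i\le\frac{1+\tau+4\tau W}{1-\tau}+\e=\frac{1+\tau+\e/2}{1-\tau}+\e\le1+2\e ,
\]
because $\tau\le\e/8$. We have proved the following theorem.

\begin{theorem}\label{thm:error}
With probability at least $4/5$, Algorithm~\ref{alg:main} returns either a certificate or a vector $x\ge(\e/n)\one$ with $Px\le(1+2\e)\one$ and $Cx\ge\one$.
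\end{theorem}

\header{Running Time Analysis.} By Lemma~\ref{lem:mean}, a step takes $O(K)$ expected time. The index is rebuilt in $O(N)$ time once every $B\ge N/K$ steps, which adds $O(K)$ per step. With Lemma~\ref{lem:repair}, a run therefore takes $O(NL^2+TK)$ expected time. Since $K\le2N$,
\[
TK=O\big(L^6K\sqrt B/\e\big)=O\big(L^6\sqrt{NK}/\e\big).
\]
Either kind of output can be checked in $O(N)$ time. We normalize and run the algorithm with $\e/2$ in place of $\e$, and repeat independently until the output passes the check. By Theorem~\ref{thm:error}, the expected number of runs is at most $5/4$.

\begin{theorem}\label{thm:time}
PCWalk solves approximate mixed packing and covering. Its output is always correct, and its expected running time is
\[
O\Big(N\log^2\frac{m+n}{\e}+\frac{\sqrt{N(m+n)}}{\e}\log^6\frac{m+n}{\e}\Big).
\]
\end{theorem}

\header{Deterministic and Parallel Computation.} The error analysis uses the walk only through the moment bounds of Lemmas~\ref{lem:mean} and~\ref{lem:variance}, and it is valid for any integer $B\ge2$. Taking $B=2$ and computing the products exactly gives the next result.

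\begin{theorem}\label{thm:parallel}
Approximate mixed packing and covering can be solved deterministically in $O(N\e^{-1}\log^6(K/\e))$ time. It can also be solved deterministically with $O(N\e^{-1}\log^8(K/\e))$ work and $O(\e^{-1}\log^9(K/\e))$ depth.
\end{theorem}

\header{Optimization.} The same bounds, up to a logarithmic factor, hold for approximating
\[
\lambda^*=\min\{\lambda: Px\le\lambda\one,\ Cx\ge\one,\ x\ge0\}.
\]
For a covering row $i$, let $\beta_i=\min_{j:C_{ij}>0}(\max_{i'}P_{i'j})/C_{ij}$, and let $\beta=\max_i\beta_i$. Covering each row by its best column gives a solution of value at most $m\beta$, which is optimal if $\beta=0$. Conversely, in any feasible $x$ each covering row has a term $C_{ij}x_j\ge1/n$, so $\lambda^*\ge\beta/n$.

A call on $(P/\lambda,C)$ either proves $\lambda^*>\lambda$ or finds a solution of value at most $(1+\e)\lambda$. Binary search over the powers of $1+\e$ thus gives a $(1+\e)^2$-approximation in $O(\log(K/\e))$ calls. Pure packing and pure covering are the cases in which $C$ or $P$ has one row.

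The other two problems named in~\cite{KY14} are also instances of \eqref{eq:lp}. A nonnegative system $Ax=b$ is the case $P=C$, after the rows are scaled. Upper bounds on the variables and a budget on the cost of a cover are packing rows.

\section{Related Work}\label{sec:related}

We review the closest solvers and then identify the sources of the techniques used above.

\header{Multiplicative weights.} Plotkin, Shmoys and Tardos~\cite{PST95} gave a general width-dependent framework, and Luby and Nisan~\cite{LN93} removed the width for pure programs. Young~\cite{Young01,Young14} did so for mixed programs and reached $\tO(N/\e^2)$ time. Mahoney et al.~\cite{MRWZ16} obtained the parallel bounds in Table~\ref{tbl:compare}. In these methods a weight changes by a factor $1+O(\e)$ at a time, and it may do so on the order of $\e^{-2}\log m$ times. Our exponential prices only shape the box, and each of them changes $O(\log m)$ times.

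\header{Sampling.} Grigoriadis and Khachiyan~\cite{GK95} solved zero-sum games by sampling rows and columns. Koufogiannakis and Young~\cite{KY14} made this approach width-independent. They already scan sorted entries against one shared random threshold, so that device predates PRSim. Chekuri and Quanrud~\cite{CQ18} apply it to mixed programs. What we take from PRSim~\cite{PRSim} is to sort by the receiving node; as there, one substochastic matrix controls both the cost and the second moment. Later work~\cite{RBS20} develops this sampler for Personalized PageRank.

Carmon, Jin, Sidford and Tian~\cite{CJST19} solve zero-sum games with entries in $[-1,1]$ to additive error $\e$ in $\tO(N+\sqrt{NK}/\e)$ time. Such a game becomes a pure packing program after its entries are shifted into $[1,3]$. Theorem~\ref{thm:time} extends their bound to mixed programs of arbitrary width.

\header{Acceleration.} Allen-Zhu and Orecchia~\cite{AO19} obtained $\tO(N/\e)$ time for packing, and Wang, Rao and Mahoney~\cite{WRM16} did so for covering. Both use randomized coordinate descent. Boob, Sawlani and Wang~\cite{BSW19} treat mixed programs with Sherman's area convexity~\cite{Sherman17}. They work in a fixed box and pay for its width.

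\header{Other Related Work.} The extragradient step is due to Korpelevich~\cite{Korpelevich76}. Algorithm~\ref{alg:step} adapts the variance-reduced version of Alacaoglu and Malitsky~\cite{AM22}, with a trailing copy in place of their random anchor. Step sizes based on row and column sums appear in the diagonal preconditioning of Pock and Chambolle~\cite{PC11}. Doubling the weights of violated constraints goes back to Clarkson~\cite{Clarkson95}. Exponential prices on variables that only grow are standard in online algorithms, including the online mixed packing and covering algorithm of Azar et al.~\cite{ABFP13}. The new ingredient here is the coupling of these parts through charges and resets, in Lemmas~\ref{lem:energy}--\ref{lem:epoch}.

Interior point methods such as~\cite{CLS21} depend only logarithmically on $1/\e$ and are faster at high accuracy. They do not run in nearly linear time on general sparse inputs.

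\section{Conclusions}\label{sec:conclusions}

PCWalk learns a rescaling under which a mixed packing and covering program can be treated as a substochastic graph, and then applies backward walks to it. The result is a width-independent running time of $\tO(N+\sqrt{N(m+n)}/\e)$, and a deterministic variant of depth $\tO(1/\e)$. Our results are asymptotic, and we have not implemented the algorithm. Its constants and logarithmic factors are large. In particular, we do not know whether the single logarithmic factor of~\cite{KY14} can be attained for mixed programs.

\appendix

\section{Inequalities}

\subsection{Ville's Inequality}
\begin{lemma}\label{lem:ville}
If $(Z_t)$ is a nonnegative supermartingale with $Z_0=1$, then $\Pr[\sup_tZ_t\ge A]\le1/A$ for every $A>0$.
\end{lemma}

\subsection{An Exponential Inequality}
\begin{lemma}\label{lem:exp}
If $|s|\le1/2$, then $\exp(-s-s^2)\le1-s$.
\end{lemma}
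\begin{proof}
The function $\ln(1-s)+s+s^2$ has derivative $s(1-2s)/(1-s)$. Its minimum on $[-1/2,1/2]$ is therefore at $s=0$, where it vanishes.
\end{proof}

\subsection{The Extragradient Inequality with Overflow}
The following is the usual extragradient estimate in one dimension, with the term caused by clipping retained.

\begin{lemma}\label{lem:clip}
For real numbers $\bar z,g,\xi$, let $\hat z=\clip(\bar z+g)$, $y=\bar z+g+\xi$ and $z'=\clip(y)$. Then
\[
z'^2+2(y-1)_+\le\bar z^2+2\hat z(g+\xi)+\xi^2-(\hat z-\bar z)^2 .
\]
\end{lemma}
\begin{proof}
In each of the cases $y<0$, $0\le y\le1$ and $y>1$, we have $z'(y-z')=(y-1)_+$. Hence
\[
2z'(z'-\bar z)+2(y-1)_+=2z'(g+\xi).
\]
Since $\hat z$ is the projection of $\bar z+g$ onto $[0,1]$, we have $(\bar z+g-\hat z)(z'-\hat z)\le0$. Together with $2\xi(z'-\hat z)\le\xi^2+(z'-\hat z)^2$, this gives
\[
2z'(g+\xi)\le2\hat z(g+\xi)+2(\hat z-\bar z)(z'-\hat z)+(z'-\hat z)^2+\xi^2 .
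\]
The lemma now follows from the identity
\[
2z'(z'-\bar z)=z'^2-\bar z^2+(z'-\hat z)^2+2(\hat z-\bar z)(z'-\hat z)+(\hat z-\bar z)^2 .\qedhere
\]
\end{proof}

\section{Proofs}\label{app:proofs}

\subsection{Proof of Lemma~\ref{lem:mean}}
\begin{proof}
Let $X_{kl}$ be the amount that node $l$ adds to $\xi_k$. The list of $l$ is sorted and $\sigma_{kl}\le1$. So $X_{kl}$ equals $\mathrm{sign}(S_{kl})d_l$ with probability $\sigma_{kl}$, and is zero otherwise. Thus $\E[X_{kl}]=S_{kl}v_ld_l/q_k$, and summing over $l$ gives the mean.

Each node reads at most one list entry that does not lead to an increment. By \eqref{eq:substochastic}, the expected number of increments is $\sum_k\sum_l\sigma_{kl}\le K$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:variance}}
\begin{proof}
Fix $k$. The variables $X_{kl}$ are independent as $l$ varies, since each $l$ draws its own threshold. We have $\xi_k=\sum_lX_{kl}$ and $Q_k=\sum_lX_{kl}^2$, so $\E[Q_k]=\sum_l\sigma_{kl}d_l^2$. By independence, Cauchy--Schwarz and $\sum_l\sigma_{kl}\le1$,
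\[
\E[\xi_k^2]\le\Big(\sum_l\sigma_{kl}|d_l|\Big)^2+\sum_l\sigma_{kl}d_l^2\le2\sum_l\sigma_{kl}d_l^2 .
\]
Multiply by $\mu_k$, sum over $k$, and use $\sum_k\mu_k\sigma_{kl}\le\mu_l$. This proves the first two claims. For the third, Lemma~\ref{lem:exp} and independence give
\[
\E\exp(-\xi_k-Q_k)=\prod_l\E\exp(-X_{kl}-X_{kl}^2)\le\prod_l\big(1-\E[X_{kl}]\big)\le\exp(-\E[\xi_k]).\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:repair}}
\begin{proof}
Put $\ell=\log_2(KT)\le L/5$. The definition of $T$ gives $T\ge24W/\e$. Hence $8m\le KT$, $1+2Wn/\e\le KT$, and $Mnm^2/\e\le(KT)^3$.

(a) Column caps are only raised. So the row loads, the prices and the column scales never decrease. Row scales are only doubled. The mass of a row is doubled in Line~1 and preserved by Raise.

(b) Since $\omega_i\le4$, we have $(Pv)_i\le\Lambda\log_2(8m)\le W$. A row scale starts at $1$, and it is doubled only when it is smaller than the load. Row loads never decrease, so $q_i\le\max\{1,2(Gv)_i\}$.

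(c) By (b) and \eqref{eq:normal}, every column cap is at most $W$, and every row scale is at most $1+2Wn/\e$. So a row scale doubles at most $\ell$ times. A row mass lies between $\e/(nm^2)$ and $M$, so it doubles at most $3\ell$ times. Hence a row is reset at most $4\ell<L$ times.

Prices and column scales lie in $[1/m,4]$, and each change at least doubles them. So each changes at most $\ell$ times. A column cap lies between $\e/n$ and $W$, and $L$ raises at least double it. So a column is raised at most $L\ell$ times, and it is reset at most $(L+1)\ell<L^2$ times. In particular, the loop in Line~4 terminates.

(d) By \eqref{eq:normal} and \eqref{eq:init}, each row initially has load at most $1=q_i$. Each column initially has load at most $m\cdot(n/\e)\cdot\e/(nm^2)=1/m\le q_j$. A row load changes only in Raise, by a factor of at most $2$, and one doubling of the scale then restores $(Gv)_i\le q_i$. The columns satisfy $(Gv)_j\le q_j$ when Line~4 ends. Every node with charge at least $L$ is reset in Line~1 or Line~3.

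It remains to bound the time. We maintain $Gv$ and $P^\top\omega$ explicitly. A reset of node $k$, or a change in its cap or price, costs $O(\deg k)$. By (c), these cost $O(NL^2)$ in total. We keep each sorted list in a balanced search tree with linked leaves. A change of $q_k$ moves $k$ within the lists of its neighbors in $O(\deg k\cdot\log K)$ time. By (c), this costs $O(NL\log K)=O(NL^2)$ in total, which also covers the initial sort and a final aborting operation.

In each call, the sets in Lines~1 and~3 and the first set $X$ in Line~4 are found in $O(K)$ time. Raise never increases a row cap and never decreases a column scale. So each later set $X$ is contained in the previous one, and we need only examine the columns that were just raised.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:energy}}
\begin{proof}
In each step, $\one^\top c_t$ is at most the sum of the row caps. This is at most $M$, since $q_i\ge1$. The run stops as soon as $D>24L^3$, so we always have $D\le24L^3+\theta M\le25L^3$.

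Consider an executed step $t$. Write $z,h$ for the vectors at its start and $z',h'$ for the vectors at the end of Algorithm~\ref{alg:step}. Define the energies
\[
\mathcal E_t=\|z\|_\mu^2+\|h\|_\mu^2,\qquad \mathcal E'_t=\|z'\|_\mu^2+\|h'\|_\mu^2,
\]
using the masses of step $t$. A node whose mass changes is reset, and then contributes no energy. So $\mathcal E_{t+1}\le\mathcal E_t'$. Since $\mathcal E_1=0$ and energies are nonnegative,
\begin{equation}\label{eq:telescope}
\sum_t(\mathcal E_t'-\mathcal E_t)\ge0 .
\end{equation}

Line~1 of Algorithm~\ref{alg:step} gives
\[
\bar z_k^2+h_k'^2=z_k^2+h_k^2-2\rho(1-\rho)(z_k-h_k)^2\le z_k^2+h_k^2-\rho(z_k-h_k)^2,
\]
as $\rho\le1/2$. Apply Lemma~\ref{lem:clip} to each node with $g=\theta f_k(a)$, multiply by $\mu_k$, and sum. If $\Gamma_t$ is the contribution of step $t$ to $\Gamma$, then
\begin{multline*}
\mathcal E'_t-\mathcal E_t+2\Gamma_t\le2\sum_k\mu_k\hat z_k\big(\theta f_k(a)+\xi_k\big)+\|\xi\|_\mu^2+2\sum_k\mu_kQ_k\\
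-\|\hat z-\bar z\|_\mu^2-\rho\|z-h\|_\mu^2 .
\end{multline*}
The vector $\hat z$ is fixed before the walk. By \eqref{eq:unbiased} and \eqref{eq:skew}, the first term on the right has conditional expectation
\[
2\theta\,u_t^\top F(u_t)=2\theta(\one^\top c_t-\one^\top p_t).
\]
We bound the next two terms by Lemma~\ref{lem:variance} with $d=\theta(\hat z-a)$, whose entries are at most $\theta$ in absolute value. Therefore
\begin{equation}\label{eq:drift}
\E_t[\mathcal E'_t-\mathcal E_t+2\Gamma_t]\le2\theta(\one^\top c_t-\one^\top p_t)+J_t,
\end{equation}
where
\[
J_t=4\theta^2\|\hat z-a\|_\mu^2-\|\hat z-\bar z\|_\mu^2-\rho\|z-h\|_\mu^2 .
\]

We claim that $\sum_tJ_t\le0$ in every run. Let $H_t$ be the value of $\|z-h\|_\mu^2$ at the start of step $t$. Just after a rebuild of the index or a reset of $k$, we have $h_k=a_k$. Each later step adds $\rho(z_k-h_k)$ to $h_k$. At the start of step $t$, fewer than $B$ steps have passed since the last such event, and $\mu_k$ has not changed since then. Cauchy--Schwarz, applied to each node, shows that in step $t$
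\[
\|h-a\|_\mu^2\le\rho^2B\sum_{\max\{0,t-B\}<s<t}H_s .
\]
Each $s$ occurs for fewer than $B$ values of $t$, and $\rho B=1$. So the sum of $\|h-a\|_\mu^2$ over all steps is at most $\sum_tH_t$. Moreover,
\[
\hat z-a=(\hat z-\bar z)+(1-\rho)(z-h)+(h-a),
\]
and hence $\|\hat z-a\|_\mu^2\le3\|\hat z-\bar z\|_\mu^2+3H_t+3\|h-a\|_\mu^2$. Since $\theta^2=\rho/25$,
\[
\sum_tJ_t\le(12\theta^2-1)\sum_t\|\hat z-\bar z\|_\mu^2+(24\theta^2-\rho)\sum_tH_t\le0 .
\]

Whether step $t$ is executed is determined before its walk, and there are at most $T$ steps. We may therefore sum \eqref{eq:drift} over the executed steps and take expectations. With \eqref{eq:telescope} and the claim, this yields $2\E[\Gamma]\le2\E[D]$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:abort}}
\begin{proof}
When a node is enlarged in Line~1 or Line~3 of Algorithm~\ref{alg:repair}, it ends an epoch in which it gained charge at least $L$. Its mass $\mu_k$ just before the enlargement is its mass during that epoch, because Line~1 does not alter the cap or scale of any column. So the epoch contributes at least $L\mu_k$ to $\Gamma$. It follows that the sum of these masses over all such enlargements is at most $\Gamma/L\le250L^2$.

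The total row mass starts at no more than $1$, and doubling $v_i$ adds $\mu_i$ to it. So it never exceeds $1+250L^2\le M$, and the run does not abort in Line~2.

For the prices, define the potential
\[
\Phi=\frac1m\sum_{\text{packing rows } i}2^{(Pv)_i/\Lambda}.
\]
Initially $\Phi\le2$, and the term of row $i$ always lies between $\omega_i$ and $2\omega_i$. Consider a call Raise$(X)$, and evaluate all quantities just before it. Let $\Delta_j=v_j/L$ for $j\in X$, and let $\Delta$ be zero on all other nodes. By Lemma~\ref{lem:repair}(b), $(P\Delta)_i\le W/L=\Lambda$. Since $2^s-1\le s$ on $[0,1]$, the call increases $\Phi$ by at most
\begin{equation}\label{eq:potential}
\sum_i2\omega_i\frac{(P\Delta)_i}{\Lambda}\le\frac2\Lambda\sum_jq_j\Delta_j .
\end{equation}

In a charged raise, $q_j\Delta_j=\mu_j/L$ for $j\in X$. So $\sum_jq_j\Delta_j$, summed over all charged raises, is at most $250L\le M$.

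In a forced raise, $q_j<(Gv)_j$ for $j\in X$. Hence
\[
\sum_jq_j\Delta_j\le\sum_j\Delta_j\sum_{\text{rows } i}G_{ij}v_i=\sum_{\text{rows } i}\mu_i\,\frac{(G\Delta)_i}{q_i}.
\]
Here $(G\Delta)_i$ is the increase in the load of row $i$. Consider the calls that begin with one particular value of $q_i$. Each ends with a load of at most $2q_i$, and the load never decreases. So their ratios $(G\Delta)_i/q_i$ sum to at most $2$. By Lemma~\ref{lem:repair}(c), there are at most $L$ such values of $q_i$. The row masses never decrease, and they sum to at most $M$ at the last call. So $\sum_jq_j\Delta_j$, summed over all forced raises, is at most $2LM$.

By \eqref{eq:potential}, after every call we have
\[
\one^\top\omega\le\Phi\le2+\frac2\Lambda(M+2LM)\le4 .
\]
Thus the run does not abort in Raise either.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:epoch}}
\begin{proof}
For an executed step $t$, let $Y_{t,k}=\E_t[\xi_k]-\xi_k-Q_k$. For other $t$, let $Y_{t,k}=0$. Fix a node $k$ and a time $t_0\le T$. By Lemma~\ref{lem:variance}, the process $\exp(\sum_{s=t_0}^tY_{s,k})$, for $t\ge t_0-1$, is a nonnegative supermartingale that starts at $1$. Apply Lemma~\ref{lem:ville} and take a union bound over $k$ and $t_0$. With probability at least $1-KT\exp(-L)\ge9/10$,
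\begin{equation}\label{eq:noise}
\sum_{s=t_0}^tY_{s,k}\le L\qquad\text{for all } k \text{ and all } t_0\le t .
\end{equation}
Assume that this holds.

We use the notation of the proof of Lemma~\ref{lem:energy}. We have $\bar z_k+h_k'=z_k+h_k$ and $y_k\le z_k'+(y_k-1)_+$. So \eqref{eq:unbiased} gives, in step $t$,
\begin{align*}
\theta f_k(\hat z)&=(y_k-\bar z_k)+Q_k+Y_{t,k}\\
&\le(z_k'+h_k')-(z_k+h_k)+\big((y_k-1)_++Q_k\big)+Y_{t,k}.
\end{align*}
Sum this over all steps of an epoch $I$ except the last. The first two terms telescope to at most $2$. The third sums to the charge at the start of the last step, which is below $L$ by Lemma~\ref{lem:repair}(d). The fourth sums to at most $L$ by \eqref{eq:noise}. The last step adds $\theta f_k(\hat z)\le2\theta\le1$. The total is at most $2L+3\le3L$. Multiplying by $q_k$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:parallel}}
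\begin{proof}
Set $B=2$ and define the other parameters as before, so $T=O(L^6/\e)$. Replace Algorithm~\ref{alg:walk} by $\xi_k=(S(v\circ d))_k/q_k$ and $Q=0$. Then \eqref{eq:unbiased} holds. Cauchy--Schwarz and \eqref{eq:substochastic} give $\|\xi\|_\mu^2\le\|d\|_\mu^2$, so the conclusions of Lemma~\ref{lem:variance} hold too.

The run is now deterministic. Lemma~\ref{lem:energy} gives $\Gamma\le25L^3$, so there is no abort by Lemma~\ref{lem:abort}. Every $Y_{t,k}$ is zero, so the event of Lemma~\ref{lem:epoch} holds. Hence a single run with error parameter $\e/2$ gives a correct output. Each step takes $O(N)$ time, and the total is $O(NL^6/\e)$.

For the parallel bound, we recompute the loads, prices and index from scratch whenever they change. A step or a call to Raise then consists of a constant number of sparse matrix-vector products, sums and entrywise operations. It takes $O(N)$ work and $O(\log N)$ depth.

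Within one call to Algorithm~\ref{alg:repair}, the sets $X$ of Line~4 are nested, as shown in the proof of Lemma~\ref{lem:repair}. A column in the last set is therefore raised in every round. By Lemma~\ref{lem:repair}(c), there are fewer than $L^2$ rounds. The total work is $O(TL^2N)=O(NL^8/\e)$, and the depth is $O(TL^2\log N)=O(L^9/\e)$.
\end{proof}

\end{document}
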